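\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Vcal}{\mathcal{V}}
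\newcommand{\Ufr}{\mathfrak{U}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\Ha}{\mathsf{Ha}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{Siegel modular forms on partial Igusa varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the degree zero coherent cohomology of the moduli space of principally polarized abelian varieties of dimension $g$ with an embedding of $\mu_{p^n}^r$ is finite whenever $r<g$, both modulo $p$ and $p$-adically. Such spaces underlie higher Hida theory, where finiteness is obtained only for the ordinary part. The result follows from an inequality of Harnack type for the poles of functions on Igusa varieties, whose optimal constant we determine for all $g$, $p$ and $n$. As a second application, we show that in characteristic $p$ the numerical dimension of every weight of vector-valued Siegel modular forms equals its Iitaka dimension.
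\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Siegel modular forms in characteristic $p$ that are defined only on part of the moduli space. On the ordinary locus such forms make up infinite-dimensional spaces, because one may divide by the Hasse invariant, and Hida theory extracts a finite piece by means of a Hecke operator at $p$. Higher Hida theory, introduced by Pilloni in \cite{Pil}, works on larger open sets, where the abelian variety is only partially ordinary. We determine whether the Hecke operator is still needed there to obtain finiteness in degree zero.

Hilbert modular surfaces show that either answer is conceivable. Let $X$ be the special fiber of such a surface at an unramified prime $p$, with partial Hasse invariants $h_1,h_2$. If $p$ is split, the forms of a fixed large weight on $X\setminus\{h_1=0\}$ make up an infinite-dimensional space. If $p$ is inert, this space is finite-dimensional. In the latter case, Diamond--Kassaei (\cite{DK}) showed that the weight of a form divisible by neither $h_1$ nor $h_2$ satisfies
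\begin{equation}\label{eq-DK}\tag{1}
k_1\leq pk_2 \quad\textrm{and}\quad k_2\leq pk_1 .
\end{equation}

We now turn to Siegel modular varieties. Fix a prime $p$, an integer $g\geq 2$ and an integer $N\geq 3$ prime to $p$, and put $k=\overline{\FF}_p$. Let $S$ be the moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure, and let $\Acal\to S$ be the universal abelian scheme. For $n\geq 1$ and $1\leq r\leq g$, the \emph{partial Igusa variety} $U_{r,n}$ is the \'etale $S$-scheme of embeddings
\[
\mu_{p^n}^r\hookrightarrow \Acal .
\]
Its image in $S$ is the locus of $p$-rank at least $r$. The same moduli problem defines a smooth $p$-adic formal scheme $\Ufr_{r,n}$ over the Witt ring $W(k)$. For $r=g$ we recover the usual Igusa variety $I_n=U_{g,n}$, a $\GL_g(\ZZ/p^n)$-cover of the ordinary locus. The complement of $U_{r,n}$ in the normalization of $S$ in $U_{r,n}$ always contains a divisor, so finiteness is not a consequence of the Koecher principle. Our main theorem is that it holds nonetheless.

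\begin{thm1}
Let $r<g$ and $n\geq 1$.
\begin{enumerate}
\item For every vector bundle $\Ecal$ on $U_{r,n}$, the space $H^0(U_{r,n},\Ecal)$ is finite-dimensional.
\item For every vector bundle $\Ecal$ on $\Ufr_{r,n}$, the $W(k)$-modules $H^0(\Ufr_{r,n},\Ecal/p^m)$ have finite length, and $H^0(\Ufr_{r,n},\Ecal)$ is free of finite rank.
\end{enumerate}
\end{thm1}

For $g=2$ and $r=1$, the quotient of $\Ufr_{1,n}$ by $(\ZZ/p^n)^\times$ is the good reduction part of the Klingen level space used in \cite{Pil}. Pilloni proved finiteness and control theorems for the ordinary part of its coherent cohomology. The theory was developed further by Boxer--Calegari--Gee--Pilloni (\cite{BCGP}) and Loeffler--Pilloni--Skinner--Zerbes (\cite{LPSZ}), and Boxer--Pilloni (\cite{BP}) treat finite slope parts for general Shimura varieties. These results also cover higher degrees, about which we say nothing, but they all cut down the cohomology by a Hecke operator at $p$. We know of no place where Theorem 1 is formulated as a conjecture. To our knowledge, it was not known even for $g=2$, $n=1$ and powers of the Hodge line bundle.

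The same method applies to vector-valued forms on $S$ itself. For $\lambda\in\ZZ^g$, let $\Vcal(\lambda)$ be the automorphic vector bundle attached to the induced representation of $\GL_g$ of highest weight $\lambda$. Our convention is that $\Vcal(1,0,\dots,0)$ is the Hodge bundle, and $\Vcal(\lambda)=0$ unless $\lambda_1\geq\dots\geq\lambda_g$. Put $M_\lambda=H^0(S,\Vcal(\lambda))$. The Iitaka dimension $\kappa(\lambda)$ is one less than the transcendence degree of $\bigoplus_{m\geq 0}M_{m\lambda}$, or $-\infty$ if $M_{m\lambda}=0$ for all $m\geq 1$. The cone conjecture of Goldring--Koskivirta (\cite{GK}), whose Siegel case is the subject of \cite{Kos24}, describes the weights with $\kappa(\lambda)\geq 0$. We control the growth of the spaces of forms along every half-line of weights, including those parallel to the boundary of that cone.

\begin{thm2}
For all $\lambda,\alpha\in\ZZ^g$, one has
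\[
\dim M_{m\lambda+\alpha}=O(m^{\kappa(\lambda)})\quad\textrm{as } m\to\infty .
\]
When $\kappa(\lambda)=-\infty$, this means that $M_{m\lambda+\alpha}=0$ for $m$ large.
\end{thm2}

In the language of birational geometry, numerical dimension and Iitaka dimension agree for all automorphic line bundles on the flag space of $S$. This fails over $\mathbb{C}$. For $\lambda=(1,0,\dots,0)$ and $m\geq 1$ there are no complex forms of weight $m\lambda$ (\cite{Wei}), whereas there are many of weight $m\lambda+\alpha$ when $\alpha$ is a large parallel weight.

Both theorems come from an analogue of \eqref{eq-DK} on Igusa varieties. Let $Y_n$ be the normalization of $S$ in $I_n$. At the generic point of a component of $Y_n\setminus I_n$, the $p^n$-torsion points that specialize to zero form a cyclic group of order $p^n$, hence define a point $u\in\PP^{g-1}(\ZZ/p^n)$. For a nonzero function $f$ on $I_n$, let $m_u(f)$ be the largest order of pole of $f$ along the components with label $u$. Orders are normalized so that the Hasse invariant vanishes to order one.

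\begin{thm3}
For every nonzero regular function $f$ on $I_n$ and all $u,e\in\PP^{g-1}(\ZZ/p^n)$, one has
\[
0\ \leq\ m_u(f)\ \leq\ C_n\, m_e(f),\qquad\textrm{where}\quad C_n=p^{2n}\,\frac{p+1}{p-1}.
\]
For every $g\geq 2$, $p$, $n$ and $N$, the constant $C_n$ is optimal.
\end{thm3}

Thus a bound on the poles of $f$ along one part of the boundary bounds them along all of it. The proof has three steps. First, where the $a$-number is one, the normal bundle of a boundary divisor is an explicit negative rational multiple of the Hodge line bundle. Second, we restrict to complete curves that come from families of abelian surfaces and so meet few other boundary divisors. Prime-to-$p$ Hecke operators put these curves in general position. Koskivirta uses density of Hecke orbits in a similar way in \cite{Kos24}, to restrict forms to a Hilbert modular subvariety; here the technique is applied inside the non-ordinary divisor. Third, a $p$-power isogeny enlarges the part of the boundary where the poles are known, until the inequality given by the curves applies.

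\subsection*{Outline of the paper}
Section 2 contains two lemmas on the Hasse--Witt map. In section 3 we state the results on Siegel varieties that we quote, and we compute how isogenies act on the boundary of the Igusa tower. Theorem 3 is proved in section 4. Theorems 1 and 2 are deduced from it in section 5.

\section{\texorpdfstring{Abelian schemes in characteristic $p$}{Abelian schemes in characteristic p}}

\subsection{The Hasse--Witt map}

Let $B$ be an abelian scheme of relative dimension $g$ over a $k$-scheme $Z$. Write $\Lcal$ for its Lie algebra, $\Omega=\Lcal^\vee$ for the Hodge bundle and $\omega=\det\Omega$. The $p$-th power operation is a linear map $\varphi\colon\Lcal^{(p)}\to\Lcal$, whose determinant is the Hasse invariant $\Ha(B)\in H^0(Z,\omega^{p-1})$. At a geometric point, the corank of $\varphi$ is the $a$-number and the stable rank of $\varphi$ is the $p$-rank.

The bundle $H=H^1_{\mathrm{dR}}(B^\vee/Z)$ has two subbundles of rank $g$, namely the Hodge filtration $H'$, with $H/H'=\Lcal$, and the conjugate filtration $H''\simeq\Lcal^{(p)}$. The map $H''\to H/H'$ is $\varphi$. Replacing $B$ by $B^\vee$ replaces $H$ by its dual, and $H'$, $H''$ by their annihilators.

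\begin{lemma}\label{lem-HW} \
\begin{enumerate}
\item The sections $\Ha(B)$ and $\Ha(B^\vee)$ cut out the same subscheme of $Z$.
\item Assume that $Z$ is a smooth projective connected curve, that $B$ is principally polarized and that all fibers have $a$-number $1$. Then $\coker\varphi$ is a line bundle of degree $\frac{p-1}{2}\deg\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both sections in (1) cut out the zero scheme of $\det(H'\oplus H''\to H)$. In (2), the map $\varphi$ has constant rank $g-1$, so $\ker\varphi=H'\cap H''$ and $\coker\varphi=H/(H'+H'')$ are line bundles. The polarization makes $H'$ and $H''$ Lagrangian, hence these line bundles are dual to each other. Therefore
\[
2\deg\coker\varphi=\deg\Lcal-\deg\Lcal^{(p)}=(p-1)\deg\omega. \qedhere
\]
\end{proof}

\subsection{Torsion points and invariant forms}\label{sec-theta}

Suppose that $B$ is principally polarized. By the Weil pairing, a section $x\in B[p](Z)$ gives a homomorphism $B[p]\to\mu_p$. Its differential is a linear form $\theta_x\colon\Lcal\to\Ocal_Z$, additive in $x$, which satisfies
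\begin{equation}\label{eq-theta}
\theta_x\circ\varphi=\theta_x^{(p)}.
\end{equation}
Over an algebraically closed field, a nonzero homomorphism $B[p]\to\mu_p$ is nonzero on the multiplicative part, so has nonzero differential. Hence $\theta_x$ and $x$ vanish at the same points.

\begin{lemma}\label{lem-Q}
Assume that $Z$ is a normal variety, that $B$ is generically ordinary and that all fibers have $a$-number at most $1$. For $x\neq 0$, the form $\theta_x$ factors as
\[
\Lcal\twoheadrightarrow\Qcal_x\xrightarrow{\ t_x\ }\Ocal_Z,
\]
where $\Qcal_x$ is a line bundle. Moreover:
\begin{enumerate}
\item On the reduced zero locus of $x$, one has $\Qcal_x=\coker\varphi$.
\item The quotient $\Ha(B)/t_x^{p-1}$ is regular. It is invertible at each point of $p$-rank $g-1$ at which $x$ vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
At a geometric point, a $\varphi$-stable hyperplane of $\Lcal$ either contains the image of $\varphi$, or is the kernel of a nonzero solution of \eqref{eq-theta}. There is at most one hyperplane of the first kind, and there are finitely many of the second. So the projective $Z$-scheme of stable hyperplanes is finite over $Z$. As $Z$ is normal, the generic kernel of $\theta_x$ extends to a stable subbundle $\Hcal\subset\Lcal$ of corank one. Put $\Qcal_x=\Lcal/\Hcal$.

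By \eqref{eq-theta}, the map induced by $\varphi$ on $\Qcal_x$ is $t_x^{p-1}$. Hence $\Ha(B)=t_x^{p-1}\det(\varphi|_{\Hcal})$. Where $x$ vanishes, the image of $\varphi$ lies in $\Hcal$ and has rank at least $g-1$, which gives (1). If in addition the stable rank is $g-1$, then $\varphi$ is bijective on $\Hcal$, which gives (2).
\end{proof}

\section{Siegel modular varieties and Igusa varieties}

\subsection{Siegel modular varieties}\label{sec-siegel}

The variety $S$ is smooth and irreducible, of dimension $d=g(g+1)/2$. Its minimal compactification $S^*$ is normal and projective, the boundary has codimension $g$, and $\omega$ extends to an ample line bundle on $S^*$ (\cite[IV.5, V.2]{FC}). Let $Y$ be the normalization of $S$ in a finite extension of its function field. Normalizing $S^*$ as well and using $g\geq 2$, we see that the spaces $H^0(Y,\omega^j)$ are finite-dimensional and that
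\begin{equation}\label{eq-koecher}
H^0(Y,\Ocal_Y)=k,\qquad \dim H^0(Y,\omega^j)=O(j^d).
\end{equation}

Let $D\subset S$ be the reduced zero locus of $\Ha=\Ha(\Acal)$, and $D^\circ\subset D$ the dense open subset where the $p$-rank is $g-1$. All geometric points of $D^\circ$ have the same polarized $p$-divisible group. In other words $D^\circ$ is a central leaf, and in particular it is smooth (\cite{Oort}). We will use the following results.

\begin{theorem}\label{thm-quoted} \
\begin{enumerate}
\item For every $g\geq 1$, the monodromy of the \'etale $p$-adic Tate module over the ordinary locus is $\GL_g(\ZZ_p)$ \textup{(}Igusa for $g=1$, and \cite[V.7]{FC}\textup{)}.
\item The leaf $D^\circ$ is irreducible \textup{(}Chai--Oort, \cite{CO}\textup{)}.
\item Let $x_0\in D^\circ(k)$. The points $x\in D^\circ(k)$ that admit a prime-to-$p$ isogeny $\Acal_{x_0}\to\Acal_x$ respecting the polarizations up to a scalar are Zariski dense in $D^\circ$.
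\end{enumerate}
\end{theorem}

Assertion (3) is the Hecke orbit theorem for this leaf, due to Chai--Oort and to D'Addezio--van Hoften. See the main theorem of \cite{DvH}, and the remark following it for $p=2$.

Fix a supersingular elliptic curve. Its products with ordinary abelian varieties of dimension $g-1$ lie in $D^\circ$. By (1) and (2), the monodromy of the \'etale Tate module over $D^\circ$ is therefore $\GL_{g-1}(\ZZ_p)$.

\subsection{Boundary valuations}\label{sec-val}

Let $F=k(S)$, choose an algebraic closure $\Fbar$, and let $A$ be the fiber of $\Acal$ over $\Fbar$. Put
\[
T=\varprojlim A[p^n](\Fbar),\qquad V=T\otimes\QQ_p,
\]
and fix a basis $e_1,\dots,e_g$ of $T$. Let $\Sigma$ be the set of valuations $v$ of $\Fbar$ centered at the generic point of $D$, normalized by $v(\Ha)=1$. Let $\Sigma^{\ord}$ be the set of valuations centered at the generic points of the other prime divisors of $S$. Define
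\[
\Rcal=\{f\in\Fbar \mid v(f)\geq 0\ \textrm{ for all } v\in\Sigma^{\ord}\}.
\]

For $v\in\Sigma$, the valuation ring $\Ocal_v$ is strictly henselian, and $A$ extends to an abelian scheme over $\Ocal_v$ whose special fiber has $p$-rank $g-1$. By the connected--\'etale sequence, the kernel of specialization on $A[p^\infty](\Fbar)=V/T$ is the image of a line of $V$. We write $u_v$ for a primitive vector of $T$ on this line. For $f\in\Rcal$ nonzero and $u\in\PP(T/p^nT)$, put
\[
m_u(f)=\max\{-v(f)\mid v\in\Sigma,\ u_v \textrm{ generates } u \textrm{ modulo } p^n\}.
\]
This set of values is finite, and it is nonempty by Theorem \ref{thm-quoted}(1).

\subsection{Partial Igusa varieties}\label{sec-igusa}

By Cartier duality and the polarization, $U_{r,n}$ classifies epimorphisms $\Acal[p^n]\to(\ZZ/p^n)^r$. Since the target is \'etale, $U_{r,n}$ is \'etale over $S$. It is also separated and of finite type. By Theorem \ref{thm-quoted}(1) the variety $I_n$ is irreducible. Projection to the last $r$ coordinates gives a map $I_n\to U_{r,n}$, whose image is the dense ordinary locus of $U_{r,n}$.

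The basis of $T$ identifies the function field of $I_n$ with a subfield $F_n\subset\Fbar$. We have $\Ocal(I_n)=\Rcal\cap F_n$, and for functions in this ring $m_u$ is the order of pole defined in the introduction.

\subsection{Isogenies}

Over $\Fbar$, the $p$-divisible group of $A$ is the product of its \'etale and multiplicative parts. So for any lattices $\Lambda_1,\Lambda_2\subset V$, there is a unique abelian variety $A(\Lambda_1,\Lambda_2)$ with a $p$-power quasi-isogeny from $A$, whose \'etale Tate module is $\Lambda_1$ and whose dual has \'etale Tate module $\Lambda_2$. Here $A^\vee$ is identified with $A$ by the polarization. One has
\[
A(T,T)=A,\qquad A(\Lambda_1,\Lambda_2)^\vee=A(\Lambda_2,\Lambda_1).
\]
All these abelian varieties have good reduction at the valuations in $\Sigma\cup\Sigma^{\ord}$. Write $\|\cdot\|_\Lambda$ for the norm on $V$ with unit ball $\Lambda$ and values in $p^\ZZ\cup\{0\}$.

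\begin{proposition}\label{prop-isog}
For every $v\in\Sigma$, one has
\[
v\bigl(\Ha(A(\Lambda_1,\Lambda_2))\bigr)=\|u_v\|_{\Lambda_1}\,\|u_v\|_{\Lambda_2}.
\]
\end{proposition}

\begin{proof}
Denote the left-hand side by $h(\Lambda_1,\Lambda_2)$, and put $\ell=\QQ_pu_v$. Suppose that $\Lambda_1\subset\Lambda_1'$ and $\Lambda_1\cap\ell=\Lambda_1'\cap\ell$. The isogeny $A(\Lambda_1,\Lambda_2)\to A(\Lambda_1',\Lambda_2)$ has constant kernel $\Lambda_1'/\Lambda_1$, on which specialization is injective. Its extension to $\Ocal_v$ is therefore \'etale, so $h(\Lambda_1,\Lambda_2)=h(\Lambda_1',\Lambda_2)$. Comparing two lattices with their intersection, we find that $h$ depends on $\Lambda_1$ only through $\Lambda_1\cap\ell$.

Next, $A(p^{-1}\Lambda_1,\Lambda_2)$ is the quotient of $A(\Lambda_1,\Lambda_2)$ by its group of $p$-torsion points, so its Frobenius twist is $A(\Lambda_1,\Lambda_2)$. Hence $h(p^{-1}\Lambda_1,\Lambda_2)=p^{-1}h(\Lambda_1,\Lambda_2)$. Together these give
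\[
h(\Lambda_1,\Lambda_2)=\|u_v\|_{\Lambda_1}\,h(T,\Lambda_2).
\]
Since $h$ is symmetric by Lemma \ref{lem-HW}(1) and $h(T,T)=1$, the formula follows.
\end{proof}

The abelian variety $A'=A(\Lambda,\Lambda)$ inherits a principal polarization and a level structure from $A$, and so defines another point of $S(\Fbar)$.

\begin{lemma}\label{lem-change}
This point lies over the generic point of $S$, and $\Fbar$ is algebraic over its field of definition. If $A$ is replaced by $A'$ in section \ref{sec-val}, then $T$ is replaced by $\Lambda$, the ring $\Rcal$ and the lines $\QQ_pu_v$ are unchanged, and $\Sigma$ is replaced by $\{\|u_v\|_\Lambda^{-2}\,v\mid v\in\Sigma\}$.
\end{lemma}

\begin{proof}
Let $B$ be an abelian variety of $p$-rank at least $g-1$ over an algebraically closed field. The local-local part of $B[p^\infty]$ is a formal group of dimension at most one, whose finite subgroups are the Frobenius kernels. So $B$ acquires no new finite subgroup schemes under field extension, and any abelian variety isogenous to $B$ descends to the same algebraically closed subfields as $B$. Consequently, two isogenous geometric points of $S$ of $p$-rank at least $g-1$ have Zariski closures of the same dimension.

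Applied to $A$ and $A'$, this gives the first assertion. Applied to their reductions, it shows that a valuation is centered at the generic point of a divisor for $A$ if and only if it is so for $A'$. Isogenies preserve the $p$-rank of the reduction and the line $\QQ_pu_v$. The new normalization is given by Proposition \ref{prop-isog}.
\end{proof}

\section{Poles of functions on Igusa varieties}

\subsection{Boundary divisors}\label{sec-div}

Let $F'\subset\Fbar$ be a finite normal extension of $F$ over which all points of $A[p](\Fbar)=T/pT$ are defined, and let $Y$ be the normalization of $S$ in $F'$. Every $x\in T/pT$ extends to a section of $\Acal[p]$ over $Y$. By flatness, each irreducible component of $\Acal[p]\times_SY$ dominates $Y$, so these sections exhaust the $p$-torsion points of every geometric fiber.

Let $\Delta$ be the divisor of $\Ha$ on $Y$. Sorting its components by the class of $u_v$ modulo $p$, we write
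\[
\Delta=\sum_{u\in\PP(T/pT)}\Delta_u .
\]
Let $x$ be a generator of $u$. The prime divisors along which $x$ vanishes are exactly the components of $\Delta_u$. Let $Y^{\leq 1}\subset Y$ be the open subset where the $a$-number is at most $1$. On $Y^{\leq 1}$, Lemma \ref{lem-Q}(2) gives
\begin{equation}\label{eq-Delta}
\Delta_u=(p-1)\divi(t_x),\qquad \Ocal(\Delta_u)\simeq\Qcal_x^{1-p}.
\end{equation}
Suppose that $\gamma\colon\Gamma\to Y^{\leq 1}$ is a map from a smooth projective connected curve, with image in the support of $\Delta_u$. By Lemma \ref{lem-Q}(1) and Lemma \ref{lem-HW}(2), we have
\begin{equation}\label{eq-deg}
\deg\gamma^*\Ocal(\Delta)=(p-1)\deg\gamma^*\omega,\qquad
\deg\gamma^*\Ocal(\Delta_u)=-\frac{(p-1)^2}{2}\deg\gamma^*\omega .
\end{equation}

\subsection{Complete curves}

We need curves as above that avoid most of the boundary.

\begin{proposition}\label{prop-curves}
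Let $\Dcal$ be a component of $\Delta_u$, let $Z\subsetneq\Dcal$ be a closed subset, and let $P\subset T/pT$ be a two-dimensional subspace containing $u$. There is a nonconstant map $\gamma\colon\Gamma\to\Dcal\cap Y^{\leq 1}$ from a smooth projective connected curve, whose image is not contained in $Z$ and does not meet $\Delta_w$ for any $w\notin\PP(P)$.
\end{proposition}

\begin{proof}
In the minimal compactification of the Siegel threefold, the zero locus of the Hasse invariant is a projective surface. It contains only finitely many superspecial points. It also contains only finitely many boundary points, since these correspond to supersingular elliptic curves. Choose an irreducible curve on this surface that passes through a point of $p$-rank one and avoids both finite sets. Its normalization $\Gamma_0$ carries a principally polarized abelian surface $B$, with Hodge bundle of positive degree, all of whose fibers have $a$-number $1$. Let $E$ be an ordinary elliptic curve with level structure. The family $B\times E^{g-2}$ gives a map $\Gamma_0\to D$ whose image contains a point $x_0\in D^\circ(k)$.

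The map $\Dcal\to D$ is finite and surjective, so the image of $Z$ is a proper closed subset of $D$. By Theorem \ref{thm-quoted}(3), there is a point $x_1\in D^\circ(k)$ outside this image with a prime-to-$p$ isogeny $\Acal_{x_0}\to\Acal_{x_1}$ respecting the polarizations up to a scalar. Over a finite \'etale cover of $\Gamma_0$, the kernel of this isogeny extends to a subgroup of $B\times E^{g-2}$. The quotient is principally polarized, and over a further cover the level structure of $x_1$ extends to it. We obtain a complete curve in $D$ through $x_1$. After one more finite cover, it lifts to a nonconstant map $\gamma\colon\Gamma\to\Dcal$. By construction
\[
\gamma^*\Acal[p]\simeq B[p]_\Gamma\times E[p]^{g-2},
\]
so $\gamma$ lands in $Y^{\leq 1}$. Its image is not contained in $Z$.

Since $\Gamma$ is reduced and connected, projection to the second factor gives a homomorphism
\[
T/pT\longrightarrow E[p]^{g-2}(\Gamma)=E[p](k)^{g-2}\simeq\FF_p^{g-2}.
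\]
It is surjective by section \ref{sec-div}. Its kernel $P'$ has dimension two and contains $u$. A section $x\notin P'$ vanishes nowhere on $\Gamma$, so $\gamma(\Gamma)$ avoids $\Delta_w$ for all $w\notin\PP(P')$.

It remains to arrange that $P'=P$. The stabilizer of $\Dcal$ in $\Aut(F'/F)$ acts on $(T/pT)/u$, the group of $p$-torsion points at the generic point of $\Dcal$. Its image is the mod $p$ monodromy group over $D^\circ$, which is $\GL_{g-1}(\FF_p)$ by section \ref{sec-siegel}. Hence it permutes transitively the two-dimensional subspaces containing $u$, and we compose $\gamma$ with a suitable element. The new curve still contains a point above $x_1$, so it is not contained in $Z$.
\end{proof}

\subsection{An inequality on a projective line}

\begin{proposition}\label{prop-line}
Let $f\in\Rcal$ be nonzero, let $P\subset T/pT$ be a two-dimensional subspace and let $u\in\PP(P)$. Then
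\[
m_u(f)\ \leq\ \frac{p+1}{p-1}\ \max_{w\in\PP(P),\ w\neq u} m_w(f).
\]
\end{proposition}

\begin{proof}
Write $M=m_u(f)$ and let $m$ be the maximum on the right. Choose $F'$ as in section \ref{sec-div} so that it contains $f$, and consider on $Y$ the $\QQ$-divisor
\[
G=\divi(f)+m\Delta+(M-m)\Delta_u .
\]
Its coefficients are non-negative, except possibly along the $\Delta_w$ with $w\notin\PP(P)$. By the definition of $M$, its coefficient along some component $\Dcal$ of $\Delta_u$ is zero. Apply Proposition \ref{prop-curves}, taking for $Z$ the intersection of $\Dcal$ with the support of $G$. In a neighborhood of $\gamma(\Gamma)$, the divisor $G$ is effective and $\QQ$-Cartier, and its support does not contain the curve. So $G$ has non-negative degree on $\Gamma$. By \eqref{eq-deg}, this reads
\[
\Bigl(m(p-1)-(M-m)\frac{(p-1)^2}{2}\Bigr)\deg\gamma^*\omega\ \geq\ 0 .
\]
As $\omega$ is ample on $Y$, we have $\deg\gamma^*\omega>0$. Hence $M-m\leq\frac{2m}{p-1}$.
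\end{proof}

\subsection{The Harnack inequality}

We prove the inequalities of Theorem 3, for any nonzero $f\in\Rcal$. After a change of basis, we may assume that $e$ is generated by $e_1$. Put
\[
\Lambda=\ZZ_pe_1\oplus p^n\ZZ_pe_2\oplus\dots\oplus p^n\ZZ_pe_g,
\]
and let $\Pi\subset\Lambda/p\Lambda$ be the hyperplane spanned by $p^ne_2,\dots,p^ne_g$. A line of $V$ reduces to $e$ in $\PP(T/p^nT)$ if and only if its reduction in $\PP(\Lambda/p\Lambda)$ lies outside $\PP(\Pi)$. On such a line the norms $\|\cdot\|_T$ and $\|\cdot\|_\Lambda$ agree.

Let $v\in\Sigma$ be such that $u_v$ does not generate $e$ modulo $p^n$. Then $\QQ_pu_v$ reduces to a point $u'\in\PP(\Pi)$. Let $P\subset\Lambda/p\Lambda$ be the span of $u'$ and $e_1$. Every point of $\PP(P)$ other than $u'$ lies outside $\PP(\Pi)$. By Lemma \ref{lem-change}, we may apply Proposition \ref{prop-line} with $A(\Lambda,\Lambda)$ in place of $A$. This gives
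\begin{equation}\label{eq-harnack}
\frac{-v(f)}{\|u_v\|_\Lambda^{2}}\ \leq\ \frac{p+1}{p-1}\,m_e(f).
\end{equation}
If $m_e(f)$ were negative, we would get $v(f)>0$ for all $v\in\Sigma$. Then $f$ would be a regular function with a zero on the normalization of $S$ in $F(f)$, so $f=0$ by \eqref{eq-koecher}. Hence $m_e(f)\geq 0$, for every $e$. Since $\|u_v\|_\Lambda\leq p^n$, we conclude from \eqref{eq-harnack} that $-v(f)\leq C_n\,m_e(f)$ for all $v\in\Sigma$.

\subsection{Optimality of the constant}

We construct functions with prescribed poles by evaluating modular forms on the abelian varieties $A(\Lambda_1,\Lambda_2)$.

\begin{lemma}\label{lem-functions}
For any lattices $\Lambda_1,\Lambda_2\subset V$, there are a nonzero $f\in\Ocal(I_n)$ and a number $c>0$ such that
\[
m_u(f)=c\int_{\tilde u+p^nT}\|w\|_{\Lambda_1}\|w\|_{\Lambda_2}\,dw\qquad\textrm{for all } u\in\PP(T/p^nT).
\]
Here $\tilde u\in T$ lifts a generator of $u$, and $dw$ is the uniform probability measure on the coset.
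\end{lemma}

\begin{proof}
Put $B=A(\Lambda_1,\Lambda_2)$. By Zarhin's trick (\cite{Zar}), the abelian variety $(B\times B^\vee)^4$ has a principal polarization. With a level $N$ structure, it defines a point $y$ of the Siegel variety $S'$ of genus $8g$, with values in a finite extension $F'$ of $F_n$. The valuations in $\Sigma$ have finitely many restrictions to $F'$, so the reductions of $y$ at these valuations form a finite set of points of $S'$. Since $\omega$ is ample, for some $b\geq 1$ there is a section $\psi$ of $\omega^{(p-1)b}$ on $S'$ that vanishes at none of them. Put $f_0=(\psi/\Ha^b)(y)$. At each valuation in $\Sigma^{\ord}$ the reduction of $y$ is ordinary, so $f_0\in\Rcal$. By Proposition \ref{prop-isog},
\[
-v(f_0)=8b\,\|u_v\|_{\Lambda_1}\|u_v\|_{\Lambda_2}\qquad(v\in\Sigma).
\]
Let $f$ be the norm of $f_0$ from $F'$ to $F_n$. Then $v(f)$ is $[F':F_n]$ times the average of $v(\sigma f_0)$ over $\sigma\in\Aut(\Fbar/F_n)$, and we may take $u_{v\circ\sigma}=\sigma^{-1}u_v$. By Theorem \ref{thm-quoted}(1), the image of $\Aut(\Fbar/F_n)$ in $\GL(T)$ is the principal congruence subgroup of level $p^n$. So $\sigma^{-1}u_v$ is uniformly distributed in $u_v+p^nT$, and the lemma follows.
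\end{proof}

Let $x_1,\dots,x_g$ be the coordinates on $V$, and put $\xi_1=x_2$ and $\xi_2=x_2-p^nx_1$. For $s\geq 1$, define lattices $\Lambda_{1,s}$ and $\Lambda_{2,s}$ by
\[
\|w\|_{\Lambda_{i,s}}=\max\bigl(|\xi_i(w)|,\ p^{-s}\|w\|_T\bigr).
\]
As $s\to\infty$, the integrand in Lemma \ref{lem-functions} tends to $|\xi_1\xi_2|$ uniformly on $T$. On $e_2+p^nT$ this function equals $1$. On $e_1+p^nT$, the coordinate $x_1$ is a unit and $x_2=p^ny$ with $y$ uniform in $\ZZ_p$. The average there is
\[
p^{-2n}\int_{\ZZ_p}|y|\,|y-x_1|\,dy
=p^{-2n}\Bigl(\frac{p-2}{p}+\frac{2}{p(p+1)}\Bigr)
=p^{-2n}\,\frac{p-1}{p+1}=\frac{1}{C_n}.
\]
Hence the functions $f_s$ given by the lemma satisfy $m_{e_2}(f_s)/m_{e_1}(f_s)\to C_n$. The proof of Theorem 3 is complete.

\section{Main results}

\subsection{Finiteness on partial Igusa varieties}

For powers of $\omega$ we have an effective statement.

\begin{theorem}\label{thm-effective}
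Let $r<g$, let $j\in\ZZ$ and let $s\in H^0(U_{r,n},\omega^j)$ be nonzero. Then $j\geq 0$, and the pullback of $\Ha^b\,s$ to $I_n$ extends to $Y_n$ for every integer
\[
b\ \geq\ \frac{C_n-1}{p-1}\,j .
\]
In particular $H^0(U_{r,n},\omega^j)$ is finite-dimensional, of dimension $O(j^d)$.
\end{theorem}

\begin{proof}
The generic point of $I_n$ maps to the point of $U_{r,n}$ given by the projection $q\colon T/p^nT\to(\ZZ/p^n)^r$ to the last $r$ coordinates. Since $r<g$, we have $q(e_1)=0$. Let $v\in\Sigma$ be such that $u_v$ and $e_1$ generate the same subgroup modulo $p^n$. Over $\Ocal_v$, the \'etale quotient of $\Acal[p^n]$ is the constant group $T/(p^nT+\ZZ_pu_v)$, and $q$ factors through it. So our $\Fbar$-point of $U_{r,n}$ extends to an $\Ocal_v$-point, and $v(s)\geq 0$.

The function $f=s^{p-1}/\Ha^j$ is regular on $I_n$, and we have just shown that $m_{e_1}(f)\leq j$. By Theorem 3, $j\geq 0$ and $-v(f)\leq C_nj$ for all $v\in\Sigma$. In other words $(p-1)v(s)\geq-(C_n-1)j$, so $\Ha^bs$ has no poles on the normal variety $Y_n$. Multiplication by $\Ha^b$ thus embeds $H^0(U_{r,n},\omega^j)$ into $H^0(Y_n,\omega^{j+(p-1)b})$, and we conclude by \eqref{eq-koecher}.
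\end{proof}

\begin{proof}[Proof of Theorem 1]
The map $U_{r,n}\to S$ is quasi-finite and separated, so $\omega$ is ample on $U_{r,n}$. Given a vector bundle $\Ecal$, some twist $\Ecal^\vee\otimes\omega^j$ is generated by finitely many sections. Then $\Ecal$ embeds into a finite sum of copies of $\omega^j$, and (1) follows from Theorem \ref{thm-effective}.

In (2), the sheaf $\Ecal/p^m$ is a successive extension of copies of $\Ecal/p$, so its module of sections has finite length by (1). The module $H^0(\Ufr_{r,n},\Ecal)$ is torsion-free and $p$-adically separated, and its reduction modulo $p$ injects into $H^0(U_{r,n},\Ecal/p)$. As $W(k)$ is complete, this module is free of finite rank.
\end{proof}

\subsection{Vector-valued forms}

Put $L=\GL(T\otimes k)=\GL_{g,k}$. A finite-dimensional representation $W$ of $L$ gives a vector bundle $\Vcal(W)$ on $S$, the standard representation giving $\Omega$. On $I_1$, the universal embedding of $\mu_p^g$ trivializes $\Omega$. Up to sign, the resulting basis is $\theta_{e_1},\dots,\theta_{e_g}$. We therefore identify
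\[
H^0(I_1,\Vcal(W))=W\otimes\Ocal(I_1).
\]

For $u\in\PP(T/pT)$, choose a complement of $u$ in $T/pT$. Let $\chi_u$ be the cocharacter of $L$ of weight $1$ on $u$ and of weight $0$ on the complement. Let $\Fil_u^aW$ be the sum of the $\chi_u$-weight spaces of weight at least $a$. It is preserved by the stabilizer of $u$ in $L$, so it does not depend on the complement. For $a\in\ZZ$, define
\[
W^a=\bigcap_{u\in\PP(T/pT)}\Fil_u^aW,\qquad
R_a=\{f\in\Ocal(I_1)\mid (p-1)v(f)\geq -a\ \textrm{ for all }v\in\Sigma\}.
\]
By \eqref{eq-theta}, the section $\delta=\theta_{e_1}\wedge\dots\wedge\theta_{e_g}$ satisfies $\delta^{p-1}=\Ha$. Multiplication by $\delta^a$ therefore identifies $R_a$ with $H^0(Y_1,\omega^a)$.

\begin{proposition}\label{prop-sandwich}
For every $W$, one has
\[
\sum_{a\geq 0}W^a\otimes R_a\ \subset\ H^0(Y_1,\Vcal(W))\ \subset\ \sum_{a\geq 0}W^a\otimes R_{\lfloor C_1a\rfloor}.
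\]
\end{proposition}

\begin{proof}
Let $v\in\Sigma$, let $x$ be the class of $u_v$ in $T/pT$ and $u$ the line it spans. Let $w_2,\dots,w_g$ be a basis of the chosen complement, and pick $t\in\Ocal_v$ with $v(t)=\frac{1}{p-1}$. By \eqref{eq-Delta}, the form $\theta_x$ is divisible by $t$. Since $v(\delta)=v(t)$, the forms $t^{-1}\theta_x,\theta_{w_2},\dots,\theta_{w_g}$ are a basis of $\Omega\otimes\Ocal_v$. It follows that $s\in W\otimes\Ocal(I_1)$ is integral at $v$ if and only if, for each $i$, its component of $\chi_u$-weight $i$ has valuation at least $-\frac{i}{p-1}$. The first inclusion follows.

For the second, let $s\in H^0(Y_1,\Vcal(W))$, let $a\in\ZZ$, and let $\ell$ be a linear form on $W$ that vanishes on $W^{a+1}$. The annihilator of an intersection is the sum of the annihilators, so $\ell=\sum_u\ell_u$ with $\ell_u$ vanishing on $\Fil_u^{a+1}W$. By the criterion above, the function $\ell_u(s)$ is zero or satisfies $m_u(\ell_u(s))\leq\frac{a}{p-1}$. By Theorem 3, it is zero if $a<0$, and it lies in $R_{\lfloor C_1a\rfloor}$ if $a\geq 0$. (To take the integer part, note that $(p-1)v$ is integer-valued on $F_1$; see Remark \ref{rmk-floor}.) The same then holds for $\ell(s)$. We conclude by applying this to the dual of a basis of $W$ adapted to the filtration $(W^a)$.
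\end{proof}

\begin{rmk}\label{rmk-floor}
Here is why $(p-1)v$ is integer-valued on $F_1$. The Hasse invariant vanishes simply along $D$, so $v(F^\times)=\ZZ$. Take the base change to the strict henselization at the generic point of $D$, and choose there a basis of $\Lcal$ whose first $g-1$ vectors are fixed by $\varphi$. The coordinates of a solution of \eqref{eq-theta} are then $g-1$ elements of $\FF_p$ and a root of an equation $y^p-hy=\beta$, where $h$ is a uniformizer and $\beta$ is the corresponding $\FF_p$-linear combination of $g-1$ matrix entries $\beta_1,\dots,\beta_{g-1}$ of $\varphi$. Since the conjugate filtration is horizontal, the Kodaira--Spencer isomorphism shows that $h,\beta_1,\dots,\beta_{g-1}$ have independent differentials. So the residues of the $\beta_i$ are $p$-independent, and adjoining the corresponding roots only enlarges the residue field. The remaining roots are obtained by adjoining $h^{1/(p-1)}$. For the proof of Theorem 2, it would do equally well to replace $\lfloor C_1a\rfloor$ by $\lceil C_1a\rceil$, which makes this remark unnecessary.
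\end{rmk}

\begin{rmk}
The $\GL_g(\FF_p)$-invariants of $W^0$ are the sections of $\Vcal(W)$ on the stack of $G$-zips, as computed by Koskivirta in \cite{Kos19} with the opposite sign convention.
\end{rmk}

\subsection{A finitely generated subring}

Let $L$ act on $k[L]$ by right translation, and let $U\subset L$ be a maximal unipotent subgroup, acting by left translation. Then $k[L]^U=\bigoplus_\lambda W(\lambda)$, where $W(\lambda)$ is the induced representation of highest weight $\lambda$, and $\Vcal(\lambda)=\Vcal(W(\lambda))$.

\begin{lemma}\label{lem-fg}
The algebra $\Bcal=\bigoplus_\lambda W(\lambda)^0$ is finitely generated.
\end{lemma}

\begin{proof}
For $\phi\in k[L]$, let $\nu_u(\phi)$ be the order at $t=0$ of $\phi(y\chi_u(t))$, where $y$ is the generic point of $L$. This is a valuation, and $\Fil^0_uk[L]=\{\nu_u\geq 0\}$. The Lang map $y\mapsto y^{(p)}y^{-1}$ makes $L$ a Galois cover, with group $\GL_g(\FF_p)$, of the open subset $\GL_g$ of the space of matrices $\Mat_g$. It sends $y\chi_u(t)$ to $y^{(p)}\chi_u(t^{p-1})y^{-1}$. By Lang's theorem, the values at $t=0$ are all the matrices whose associated semilinear map has stable rank $g-1$, and these are dense in the irreducible hypersurface $\{\det=0\}$. So $\nu_u$ is centered at the generic point of this hypersurface. The Galois group permutes the $\nu_u$, hence up to scaling they are all the valuations with this center.

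It follows that $\bigcap_u\Fil_u^0k[L]$ is the integral closure of $k[\Mat_g]$ in the Lang cover, and so is finitely generated. The group $L$ acts rationally on this algebra by left translation, and $\Bcal$ is the subalgebra of $U$-invariants. By the theorem of Had\v{z}iev and Grosshans (\cite[Theorem 9.4]{Gro}), valid in every characteristic, the $U$-invariants of a finitely generated algebra with a rational action of $L$ are finitely generated.
\end{proof}

Consider the graded ring of all vector-valued forms on $Y_1$,
\[
\widetilde M=\bigoplus_\lambda H^0(Y_1,\Vcal(\lambda))\ \subset\ k[L]^U\otimes\Ocal(I_1).
\]
It is a domain, and its ring of invariants under $\GL_g(\FF_p)$ is $\bigoplus_\lambda M_\lambda$.

\begin{theorem}\label{thm-subring}
There are a finitely generated graded subalgebra $\Ccal\subset\widetilde M$ and a constant $c$ such that
\[
\dim\widetilde M_\lambda\ \leq\ c\,\dim\Ccal_\lambda\qquad\textrm{for all }\lambda\in\ZZ^g .
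\]
\end{theorem}

\begin{proof}
Since $\omega$ is ample, there are $a_0\geq 1$ and algebraically independent functions $z_1,\dots,z_d\in R_{a_0}$. Let $\Ccal$ be the algebra generated by $\Bcal\otimes 1$ and the elements $\det^{a_0}\otimes z_i$. It lies in $\widetilde M$ by Proposition \ref{prop-sandwich}, and it is finitely generated by Lemma \ref{lem-fg}. Multiplication by $\det^a$ identifies $W(\lambda-(a,\dots,a))^0$ with $W(\lambda)^a$. Hence $\Ccal_\lambda$ is the direct sum of the spaces $W(\lambda)^{ja_0}\otimes z$, where $j\geq 0$ and $z$ runs through the monomials of degree $j$ in the $z_i$.

Put $n_a=\dim W(\lambda)^a/W(\lambda)^{a+1}$. Counting monomials and using Proposition \ref{prop-sandwich}, we get
\[
\dim\Ccal_\lambda=\sum_{a\geq 0}n_a\binom{\lfloor a/a_0\rfloor+d}{d},\qquad
\dim\widetilde M_\lambda\leq\sum_{a\geq 0}n_a\dim R_{\lceil C_1a\rceil}.
\]
The binomial coefficient is at least a positive constant times $(a+1)^d$. By \eqref{eq-koecher}, $\dim R_{\lceil C_1a\rceil}$ is at most a constant times $(a+1)^d$. Neither constant depends on $\lambda$, so we may compare the two sums term by term.
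\end{proof}

\subsection{Proof of Theorem 2}

Fix $\lambda$ and $\alpha$. Adjoin to $\Ccal$ a variable of weight $-\lambda$. The parts of weight $0$ and of weight $\alpha$ of the resulting $\ZZ^g$-graded algebra are
\[
\Ccal^{(\lambda)}=\bigoplus_{m\geq 0}\Ccal_{m\lambda}\qquad\textrm{and}\qquad\bigoplus_{m\geq 0}\Ccal_{m\lambda+\alpha}.
\]
By invariant theory for tori, the first is a finitely generated algebra and the second is a finite module over it. We have $\Ccal_0=k$ by \eqref{eq-koecher}. Let $\tau$ be the transcendence degree of $\Ccal^{(\lambda)}$. If $\tau=0$, then $\Ccal_{m\lambda+\alpha}=0$ for $m$ large, and otherwise $\dim\Ccal_{m\lambda+\alpha}=O(m^{\tau-1})$. By Theorem \ref{thm-subring}, the same holds for $\widetilde M_{m\lambda+\alpha}$, and so for its subspace $M_{m\lambda+\alpha}$.

Finally, $\Ccal^{(\lambda)}$ is contained in the domain $\bigoplus_m\widetilde M_{m\lambda}$, which is integral over its ring of $\GL_g(\FF_p)$-invariants $\bigoplus_mM_{m\lambda}$. Hence $\tau-1\leq\kappa(\lambda)$ whenever $\tau\geq 1$. This proves Theorem 2.

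\begin{rmk}
Theorem \ref{thm-subring} says that $\widetilde M$ has the size of a finitely generated ring in every weight, up to a bounded factor. It does not show that $\widetilde M$ or $\bigoplus_\lambda M_\lambda$ is finitely generated, and we make no claim in this direction.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{BCGP} G. Boxer, F. Calegari, T. Gee and V. Pilloni, \emph{Abelian surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES \textbf{134} (2021), 153--501.

\bibitem{BP} G. Boxer and V. Pilloni, \emph{Higher Coleman theory}, preprint, arXiv:2110.10251.

\bibitem{CO} C.-L. Chai and F. Oort, \emph{Monodromy and irreducibility of leaves}, Ann. of Math. \textbf{173} (2011), 1359--1396.

\bibitem{DvH} M. D'Addezio and P. van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.

\bibitem{DK} F. Diamond and P. Kassaei, \emph{Minimal weights of Hilbert modular forms in characteristic $p$}, Compos. Math. \text{153} (2017), 1769--1778.

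\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Ergeb. Math. Grenzgeb. (3) \textbf{22}, Springer, 1990.

\bibitem{GK} W. Goldring and J.-S. Koskivirta, \emph{Automorphic vector bundles with global sections on $G$-$\mathrm{Zip}^{\mathcal{Z}}$-schemes}, Compos. Math. \textbf{154} (2018), 2586--2605.

\bibitem{Gro} F. Grosshans, \emph{Algebraic homogeneous spaces and invariant theory}, Lecture Notes in Math. \textbf{1673}, Springer, 1997.

\bibitem{Kos19} J.-S. Koskivirta, \emph{Automorphic forms on the stack of $G$-zips}, Results Math. \textbf{74} (2019).

\bibitem{Kos24} J.-S. Koskivirta, \emph{The cone conjecture for vector-valued Siegel automorphic forms}, arXiv preprint, 2024.

\bibitem{LPSZ} D. Loeffler, V. Pilloni, C. Skinner and S. L. Zerbes, \emph{Higher Hida theory and $p$-adic $L$-functions for $\mathrm{GSp}_4$}, Duke Math. J. \textbf{170} (2021), 4033--4121.

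\bibitem{Oort} F. Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. \textbf{17} (2004), 267--296.

\bibitem{Pil} V. Pilloni, \emph{Higher coherent cohomology and $p$-adic modular forms of singular weights}, Duke Math. J. \textbf{169} (2020), 1647--1807.

\bibitem{Wei} R. Weissauer, \emph{Vektorwertige Siegelsche Modulformen kleinen Gewichtes}, J. Reine Angew. Math. \textbf{343} (1983), 184--202.

\bibitem{Zar} Yu. G. Zarhin, \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. \textbf{79} (1985), 309--321.

\end{thebibliography}

\end{document}
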